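# Stable shock formation for the two-dimensional inviscid primitive equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional inviscid primitive (hydrostatic Euler) equations in a periodic channel form a shock from an open set of smooth initial data. No symmetry or analyticity is assumed. The solution is controlled in the whole channel up to its first singularity, which occupies one vertical line. Near that line it is asymptotically self-similar, with the stable Burgers profile in the horizontal direction and a neutral Rayleigh mode in the vertical direction. Along the way we prove local well-posedness in $C^\infty$ for spectrally stable monotone flows, without convexity.

## 1. Introduction

We study, for $x\in\mathbb T=\mathbb R/\mathbb Z$ and $z\in[0,1]$,

$$u_t+uu_x+wu_z+p_x=0,\quad p_z=0,\quad u_x+w_z=0,\quad w|_{z=0,1}=0,\quad \int_0^1u\,dz=0. \tag{1.1}$$

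The last condition fixes the Galilean frame. Averaging in $z$ shows that we may take $p=-\int_0^1u^2dz$. "Smooth" means $C^\infty$ up to the boundary, and all data have zero vertical mean.

### Known results

System (1.1) is locally well-posed for analytic data [KTVZ], for data with $u_{zz}\ne0$ [B, MW], and for combinations of the two [KMVW]. In general it is ill-posed in Sobolev spaces [R, HN].

Cao, Ibrahim, Nakanishi and Titi [CINT] and Wong [W] proved that smooth solutions can break down. Both proofs need $u_0$ to be constant on a vertical line, a condition of infinite codimension, and neither identifies the first singularity. For a class of convex data, Cañulef-Aguilar [CA] proved that either the solution blows up or convexity is lost.

For solutions odd in $x$, the trace $u_x|_{x=0}$ solves a closed one-dimensional equation. Collot, Ibrahim and Lin [CIL] described a stable blow-up of this trace. Collot, Ibrahim and Qian [CIQ] recently refined the description and extended the trace to an analytic solution in a shrinking strip $|x|\lesssim(T-t)^{3/2}$. Both papers point out that the solution of (1.1) itself might become singular earlier, away from the axis.

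### New results

A *profile* is a smooth function $U$ on $[0,1]$ with $U'>0$ and $\int_0^1U\,dz=0$. We call it *hyperbolic* if

$$D_U(c)=\int_0^1\frac{dz}{(U(z)-c)^2}$$

has no zero with $\operatorname{Im}c>0$, and $D_U(c+i0)\neq0$ for $U(0)<c<U(1)$. A datum or a solution is hyperbolic if its restriction to each vertical line is a hyperbolic profile.

Let $\Psi$ be the stable Burgers profile, defined by $\Psi(r)+\Psi(r)^3=r$.

**Theorem 1 (stable shock formation).** *There is a nonempty set of smooth data, open in the $C^\infty$ topology, such that each datum in it has a blow-up time $T\in(0,\infty)$ and a blow-up position $x_*\in\mathbb T$ with the following properties.*

*(a) System (1.1) has a unique smooth solution on $[0,T)$. This solution is hyperbolic, and it extends smoothly to $t=T$ away from $x=x_*$. The functions $p$ and $\partial_z^ju$, $j\geq0$, stay bounded in $C^{1/3}$.*

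*(b) There are a profile $U_*$, constants $c\in(U_*(0),U_*(1))$ and $\kappa>0$, and a smooth function $\phi$ with*

$$(U_*-c)\phi''=U_*''\phi,\qquad \phi(0)=\phi(1)=0,\qquad \phi>0\text{ on }(0,1),$$

*for which the following holds. Put $\tau=T-t$, $\hat x=x-x_*+c\tau$ and $\lambda=\tau^{1/2}+|\hat x|^{1/3}$. As $\lambda\to0$, uniformly in $z$,*

$$u=U_*(z)+\frac{\tau^{1/2}}{\kappa}\,\Psi\Big(\frac{\kappa\hat x}{\tau^{3/2}}\Big)\phi'(z)+O(\lambda^2),\tag{1.2}$$

$$(u_x,w)=\frac1\tau\,\Psi'\Big(\frac{\kappa\hat x}{\tau^{3/2}}\Big)\Big[\big(\phi'(z),-\phi(z)\big)+O(\lambda)\Big].\tag{1.3}$$

*(c) The quantities $T,x_*,c,\kappa,U_*,\phi$ depend continuously on the datum.*

In particular $\tau\|u_x\|_\infty\to\|\phi'\|_\infty$ and $\tau\|w\|_\infty\to\|\phi\|_\infty$. At the blow-up time,

$$u(T,x,z)=U_*(z)+\kappa^{-2/3}(x-x_*)^{1/3}\phi'(z)+O(|x-x_*|^{2/3}).$$

Openness means that every smooth perturbation that is small in a single $C^N$ norm is allowed. The set therefore also contains analytic data. To my knowledge, this is the first proof that blow-up for (1.1) occurs on an open set of data, and the first description of a stable singularity of the full system.

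The mechanism differs from that of [CIL, CIQ], and we do not decide whether theirs can occur as a first singularity. Our solutions also solve the three-dimensional primitive equations with constant temperature and no rotation, but stability is proved only within (1.1).

**Theorem 2 (well-posedness without convexity).** *Every smooth hyperbolic datum has a $C^\infty$ neighbourhood on which (1.1) has a unique smooth solution for a uniform positive time. The solution depends continuously on the datum in $C^\infty$.*

This covers all small smooth perturbations of Couette flow. For monotone shear flows the hypothesis is sharp up to the borderline case, because a non-real zero of $D_U$ makes the linearized problem ill-posed [R].

### Method and credits

We recover each fluid column at time $t$ directly from the initial data, by solving an elliptic boundary value problem in a complexified velocity variable. We call its solutions *discs*. If the pressure replaces $x$ as a parameter, the elliptic problem stays nondegenerate at the shock. Stability then follows from the implicit function theorem.

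Several ingredients come from earlier work.

- The kinetic formulation is due to Zakharov [Z].
- The hyperbolicity condition and the Riemann invariants used in §2 come from Teshukov's theory of long waves with a free surface [T] (see [CEGP]). Chesnokov [C] adapted it to a rigid lid. Theorem 2 is the existence statement that this theory suggests.
- Riemann–Hilbert problems and holomorphic discs were used for related integrable equations by Manakov and Santini [MS], who also studied wave breaking, and by LeBrun and Mason [LM].
- Viewing a shock as a degenerate change of variables is Alinhac's geometric blow-up [A].
- The model in §5 was suggested by the $5/2$-cusp of Hele-Shaw flow [H] and its relation to the Burgers equation [TWZ]. Fitting a source term to a prescribed disc is in the spirit of the designer potentials of [RW].

## 2. Preliminaries

### 2.1 Kinetic formulation

For a profile $U$ set

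$$u_-=U(0),\quad u_+=U(1),\quad m=\frac{u_++u_-}2,\quad \ell=\frac{u_+-u_-}2,\quad p=-\int_0^1U^2dz,\quad f=(U^{-1})'.$$

Profiles correspond bijectively to smooth positive densities $f$ on a compact interval $[u_-,u_+]$ with mass $1$ and mean $0$. The Cauchy integral

$$\Gamma(v)=\int_{u_-}^{u_+}\frac{f(v')\,dv'}{v'-v}$$

has no finite zero. It satisfies $\Gamma'=D_U$ and $\operatorname{Im}\Gamma(v+i0)=\pi f(v)$. Expanding at $v=\infty$ gives

$$v=-\Gamma^{-1}+p\,\Gamma+O(\Gamma^2).\tag{2.1}$$

**Lemma 2.1.** *A smooth family of profiles $u(t,x,\cdot)$ solves (1.1) if and only if $L=\partial_t+v\partial_x-p_x\partial_v$ is tangent to the surfaces $v=u_\pm$ and $Lf=0$. In that case $L\Gamma=0$ for complex $v$.*

*Proof.* For a solution, $L$ is the material derivative in the coordinates $(t,x,v=u)$, and $f=1/u_z$ is transported.

Conversely, put $z=\int_{u_-}^vf$ and $w=Lz$. Tangency gives $w=0$ at $z=0,1$. In the coordinates $(t,x,z)$ we have $L=\partial_t+u\partial_x+w\partial_z$ and $Lu=-p_x$. Moreover $\partial_vw=Lf+z_x=z_x$, which says that $w_z=-u_x$.

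Finally, $L(f\mathbf 1_{[u_-,u_+]})=0$ in distributions. Testing against $(v'-v)^{-1}$ and using $\int f=1$ gives $L\Gamma=0$. ∎

After a change of variable $x=X(t,y)$ and multiplication by $X_y$, the vector field becomes

$$L=X_y\partial_t+(v-X_t)\partial_y-p_y\partial_v.\tag{2.2}$$

A *generalized solution* is a smooth function $X(t,y)$ together with a smooth family of profiles $U(t,y,\cdot)$ such that (2.2) is tangent to $v=u_\pm$ and annihilates $f$. Wherever $X_y\ne0$, it defines a solution of (1.1) by $u(t,X(t,y),z)=U(t,y,z)$.

### 2.2 The strip

Let $S=\{\zeta=s+i\sigma:|\sigma|\le\pi\}$, and put

$$V(\zeta)=m-\ell\coth(\zeta/2),\qquad M=\Gamma\circ V,\qquad V_\zeta=\frac{(V-u_-)(V-u_+)}{2\ell}.$$

The map $V$ takes the interior of $S$ onto the complement of $[u_-,u_+]$ in the Riemann sphere, with $V(0)=\infty$. The line $\sigma=\pi$ goes to the upper side of the slit. The *ends* $s\to\pm\infty$ go to $u_\mp$.

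A function on $S$ is *symmetric* if $\varphi(\bar\zeta)=\overline{\varphi(\zeta)}$. For $0<\delta<1$ we use two real Banach spaces:

- $\mathcal Y_\delta$ consists of the symmetric $\varphi$ with $\cosh(\delta s)\varphi\in C^{0,1/2}(S)$.
- $\mathcal X_\delta$ consists of the symmetric functions that are real on $\partial S$ and have the form $c_0+c_1\tanh s+\varphi$, with $c_j\in\mathbb R$ and $\cosh(\delta s)\varphi\in C^{1,1/2}(S)$.

We write $O^*$ for a term that is $O(e^{-\delta|s|})$ at an end for every $\delta<1$, together with all its derivatives, including those in any parameters. Bounds are always locally uniform in the parameters.

**Lemma 2.2.**

*(i) Let $\varphi$ be symmetric and holomorphic inside $S$, with $|\varphi|\le C(1+|s|)^n$. Suppose it is continuous and real on $\partial S$, except possibly at finitely many points. Then $\varphi$ is a real constant.*

*(ii) The operator $\bar\partial:\mathcal X_\delta\to\mathcal Y_\delta$ is onto, with kernel $\mathbb R$.*

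*(iii) For a smooth family of profiles, $M$ is smooth on $S$. As $s\to\pm\infty$,*
$$M=f(u_\mp)\zeta+r_\pm+O^*,$$
*with $r_\pm$ real and independent of $\zeta$. All terms depend continuously on the family in $C^\infty$.*

*Proof.* (i) The boundary values at $s\pm i\pi$ agree. So $\varphi$ extends to a $2\pi i$-periodic entire function of polynomial growth.

(ii) The kernel is given by (i). A right inverse is

$$\mathcal T\varphi(\zeta)=\frac1{2\pi}\int_S\coth\Big(\frac{\zeta-\zeta'}2\Big)\varphi(\zeta')\,ds'd\sigma'.$$

This function is symmetric and periodic, hence real on $\partial S$. Since $\coth(\zeta/2)=\pm1+O(e^{-|s|})$ and $\delta<1$, it equals $\pm\frac1{2\pi}\int_S\varphi+O(e^{-\delta|s|})$ at the ends. The weighted $C^{1,1/2}$ bound follows from the Hölder estimate for the Cauchy transform on smooth domains [V, Ch. I], applied on pieces of unit length.

(iii) Let $F(s)=f(m-\ell\tanh(s/2))$. The function $M-\zeta F(s)$ is symmetric, real on $\partial S$, of at most linear growth, and zero at $0$. Its $\bar\partial$-derivative is $-\zeta F'/2=O^*$. By (i) it differs from $\mathcal T(-\zeta F'/2)$ by a constant. Derivatives in $s$ and in the parameters commute with $\mathcal T$, and $M_\sigma=iM_s$. ∎

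We have $M_\zeta=D_U(V)V_\zeta$ and $M_\zeta(0)=1/(2\ell)$, and $D_U>0$ on $\mathbb R\setminus[u_-,u_+]$. Hence

$$U\text{ is hyperbolic}\iff \inf_S|M_\zeta|>0 .$$

This is an open condition. It holds for linear profiles, for which $M=\zeta/(2\ell)$.

### 2.3 Uniqueness

**Proposition 2.3.** *Let $u,\tilde u$ be smooth solutions, with $u$ hyperbolic, $\tilde u_z>0$ and $|\tilde u|\le\Lambda$. Suppose they are defined over $[0,\tau]\times\mathbb T$, or over a trapezoid $\{0\le t\le\tau,\ x_1+\Lambda t\le x\le x_2-\Lambda t\}$. If they agree at $t=0$, they agree everywhere.*

*Proof.* We have $\zeta=\log\frac{v-u_+}{v-u_-}$ and $L(v-u_\pm)=-(v-u_\pm)\partial_xu_\pm$. In strip coordinates, therefore, $L=\partial_t+V\partial_x-2\ell_x\partial_\zeta$.

Put $\Phi=(M-\tilde M)/M_\zeta$. From $LM=\tilde L\tilde M=0$ we get

$$\tilde L\Phi=(\tilde V-V)\frac{M_x}{M_\zeta}-2(\tilde\ell-\ell)_x-\Phi\,\frac{\tilde LM_\zeta}{M_\zeta}.$$

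The term that loses a derivative is real. On the line $\sigma=\pi$, where $\tilde L$ acts as a real vector field, $R=\operatorname{Im}\Phi$ thus satisfies

$$|\tilde LR|\le C(1+|s|)\big(|m-\tilde m|+|\ell-\tilde\ell|\big)+C|\Phi|.\tag{2.3}$$

Let $\|\cdot\|$ be the norm of $L^2(\cosh^{-2}(s/2)\,ds)$. The function $H=\Phi/\sinh(\zeta/2)$ is holomorphic, symmetric and exponentially decaying, and

$$\tfrac12\big(H(s+i\pi)+H(s-i\pi)\big)=R/\cosh(s/2).$$

Taking Fourier transforms gives $\|H(\cdot+i\sigma)\|_{L^2}\le2\|R\|$ for $|\sigma|\le\pi$. By (2.1), $m$ and $\ell$ are smooth functions of $M_\zeta(0)$ and $M_{\zeta\zeta}(0)$. So the right side of (2.3) has norm at most $C\|R\|$.

Integration by parts gives $\frac d{dt}\int\|R\|^2dx\le C\int\|R\|^2dx$, the lateral boundary terms being nonpositive. Thus $R=0$, and $M=\tilde M$. ∎

## 3. Discs

Trace a fluid column back to the initial time. The result is a curve along which the initial value of $\Gamma$ extends holomorphically, because $\Gamma$ is transported. A disc fills in this curve. Its two equations express the conservation of $\Gamma$ and of the area $dx\wedge dv$.

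### 3.1 Definition

A *target* consists of a smooth family $u_0(x,\cdot)$ of hyperbolic profiles, with $x$ in an open interval $I$, and a function $B\in C_c^\infty(\mathbb C\setminus\{0\})$ with $B(\bar\mu)=\overline{B(\mu)}$. We take $B=0$ except in §5.

Write $M_0(x,h)$ and $V_0(x,h)$, $h\in S$, for the functions associated with $u_0$. Set

$$k=\frac{\partial_xM_0}{\partial_hM_0},\qquad A=\frac{\partial_hV_0}{\partial_hM_0},\qquad a=\frac{(\partial_x-k\partial_h)A}{A}.$$

The operator $\partial_x-k\partial_h$ is differentiation at fixed $M_0$. By (2.1),

$$A=M_0^{-2}(1+O(h^2)),\qquad a=O(h^2)\qquad(h\to0).\tag{3.1}$$

The functions $k$ and $a$ are smooth, and holomorphic in $h$. By Lemma 2.2(iii), they and all their derivatives are $O(1+|h|)$, with continuous dependence on $u_0$.

A *disc* is a triple

$$\xi\in\mathcal X_{1/2},\qquad h\in\zeta+\mathcal X_{1/4},\qquad q\in\mathcal X_{1/2}\oplus\mathbb R\coth(\zeta/2)$$

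with the following properties, where $\mu=M_0(\xi,h)$:

- $\xi$ is real, with values in a compact subset of $I$.
- $h(0)=0$, and $\pi-|\operatorname{Im}h|\ge c_0(\pi-|\sigma|)$ for some $c_0>0$.
- $q=\xi$ on $\partial S$, and $\mu(\partial S)$ is disjoint from $\operatorname{supp}B$.
- For $\zeta\neq0$, with the coefficients evaluated at $(\xi,h)$,

$$\bar\partial h+k\,\bar\partial\xi=0,\qquad \bar\partial q-(\xi-q)\,a\,\bar\partial\xi+A^{-1}B(\mu)\,\bar\partial\bar\mu=0.\tag{3.2}$$

The conditions on the ranges of $\xi$, $h$ and $\mu$ are open. With $W=A(\xi-q)$, the equations read

$$\bar\partial\mu=0,\qquad \bar\partial W=A\,\bar\partial\xi+B(\mu)\,\bar\partial\bar\mu.\tag{3.3}$$

As a function of $\nu=-\coth(\zeta/2)$, $\mu$ is holomorphic off $[-1,1]$, vanishes at infinity, and grows at most logarithmically at $\pm1$. It is therefore the Cauchy integral of $\pi^{-1}\operatorname{Im}\mu(\nu+i0)$. This density is positive, because $h$ preserves the line $\sigma=\pi$. A unique change of variable $v=m+\ell\nu$ with $\ell>0$ gives it mass $1$ and mean $0$.

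So a disc has its own $f,m,\ell,u_\pm,p,V$, and

$$V=-\mu^{-1}+p\mu+O(\mu^2)\qquad(\zeta\to0).\tag{3.4}$$

We do not yet know that $f$ is smooth. Note that $\mu$ and $h$ vanish only at $0$, and that $\mu_\zeta$ has positive limits at the ends.

The *time* $t$ and the *position* $x$ of a disc are the real numbers defined by

$$q=x-tV+o(1)=x+t/\mu+o(1)\qquad(\zeta\to0).$$

When $B=0$, the *trivial disc* $(\xi,h,q)=(x,\zeta,x)$ has time $0$, position $x$ and $\mu=M_0(x,\cdot)$.

### 3.2 Families of discs solve the equation

A *variation* of a disc is a solution $(\dot\xi,\dot h,\dot q)$ of the linearization of (3.2), in the corresponding linear spaces, with $\dot h(0)=0$ and $\dot q=\dot\xi$ on $\partial S$. It induces variations $\dot\mu,\dot t,\dot x,\dot p$, and so on.

Put $\beta=A\,d\xi+B\,d\bar\mu-dW$ and

$$\Theta=\beta\wedge d\mu=\big(A\,[dq-(\xi-q)a\,d\xi]+B\,d\bar\mu\big)\wedge d\mu.\tag{3.5}$$

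We evaluate these forms on variations and on $\partial_s$. On $\partial S$ we have $W=0$ and $B(\mu)=0$, so

$$\Theta=A\,d\xi\wedge d\mu=\partial_hV_0\,d\xi\wedge dh\quad\text{on }\partial S.\tag{3.6}$$

The last expression is real.

**Lemma 3.1.** *The value of $\Theta$ on two variations is holomorphic for $\zeta\ne0$. For each variation,*

$$\dot\beta\,\mu_\zeta-\beta_s\,\dot\mu=(\dot x-V\dot t)\,V_\zeta,\tag{3.7}$$

*where $\dot\beta$ and $\beta_s$ are the values of $\beta$ on the variation and on $\partial_s$.*

*Proof.* Regard $A$ locally as a function of $(\xi,\mu)$, holomorphic in $\mu$. Linearizing (3.3) gives

$$\bar\partial\dot\mu=0,\qquad \bar\partial\dot\beta=-(A_\mu\bar\partial\xi+B_\mu\bar\partial\bar\mu)\,\dot\mu.$$

The pair $(\mu_\zeta,\beta_s)$ solves the same system in distributions. The determinant of any two solutions is holomorphic, which proves the first claim.

Let $N$ be the left side of (3.7). The quotient $N/V_\zeta$ is symmetric, holomorphic for $\zeta\ne0$, and real on $\partial S$. By (3.5) it grows at most polynomially, since $A/V_\zeta$ is bounded at the ends.

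Near $0$ write $q=x+t/\mu+q_1$, where $q_1$ and $\dot q_1$ are $C^1$ and vanish at $0$. We have $\dot\mu=O(\zeta)$ and $(\xi-q)a=O(\zeta)$. The term $t\,d(1/\mu)$ drops out of (3.5). Using (3.1) and (3.4),

$$N=A\mu_\zeta\big(\dot x+\dot t/\mu+O(\zeta)\big)=V_\zeta\big(\dot x-V\dot t+O(\zeta)\big).$$

Now apply Lemma 2.2(i) to $N/V_\zeta-\dot x+V\dot t$. ∎

**Lemma 3.2.** *Consider discs depending smoothly on $(t,y)$, with time $t-t_0$ and position $X(t,y)$. There is a smooth real function $\gamma(t,y)$ such that $\Theta(\partial_t,\partial_y)=-\gamma V_\zeta$, and*

$$L=X_y\partial_t+(V-X_t)\partial_y-\gamma\,\partial_\zeta\quad\text{satisfies}\quad L\mu=0,\quad LV=-p_y.\tag{3.8}$$

*In the variables $(t,y,v)$, this $L$ is (2.2). It is tangent to $v=u_\pm$, and $Lf=0$ for $u_-<v<u_+$.*

*Proof.* By (3.7),

$$\mu_\zeta\,\Theta(\partial_t,\partial_y)=-V_\zeta\big[X_y\mu_t+(V-X_t)\mu_y\big].$$

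So $\Theta(\partial_t,\partial_y)/V_\zeta$ is bounded near $0$ and grows at most linearly. By (3.6) and Lemma 2.2(i) it is a real constant $-\gamma$. This gives $L\mu=0$.

The function $LV$ is a polynomial in $V$. Applying $L$ to (3.4) shows that $LV\to-p_y$ as $V\to\infty$. Hence $LV=-p_y$, and letting $s\to\pm\infty$ in this identity gives the tangency. The imaginary part of $L\mu=0$ on $\sigma=\pi$ is $Lf=0$. ∎

### 3.3 Deforming a disc

We use three terms.

- A disc is *tame* if it is smooth apart from the pole of $q$, and each of $\xi$, $h-\zeta$, $q$ equals a constant plus $O^*$ at each end.
- It is *regular* if $\mu_\zeta$ has no zero on $S$.
- It is *cusped* if the only zeros of $\mu_\zeta$ are simple zeros at a pair $\zeta_c,\bar\zeta_c\in\partial S$, and $\xi_s=h_s=0$ there. We then put $c=V(\zeta_c)$.

The interior values of $\xi$ are a gauge freedom. Near a tame disc $(\xi^\circ,h^\circ,q^\circ)$ we fix them by

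$$\xi=\xi^\circ+E(q-q^\circ),\qquad (E\varphi)(s+i\sigma)=\varphi(s+i\pi).\tag{3.9}$$

The left sides of (3.2) then define a map $\mathcal F(h,q)\in\mathcal Y_{1/4}\times\mathcal Y_{1/2}$ on nearby pairs with $h(0)=0$. We extend $t,x,p$ to smooth functions of all such pairs, by computing the Taylor coefficients of $\mu$ with Cauchy's formula on $|\zeta|=1$.

**Proposition 3.3.** *The map $\mathcal F$ is smooth. It and its derivatives depend continuously on $u_0\in C^\infty$. At the tame disc:*

*(a) $D\mathcal F$ is Fredholm of index $2$.*

*(b) If the disc is regular, then $D(\mathcal F,t,x)$ is invertible. Moreover, every variation with $\dot t=\dot x=0$ has $\dot\mu=0$, whether or not it respects (3.9).*

*(c) If the disc is cusped, then $D(\mathcal F,t,p)$ is invertible.*

*Proof.* The map is built from products and from compositions with smooth functions, so only the ends and the pole need checking. The linear growth of $k$ is absorbed by the gap between the weights $1/2$ and $1/4$. That of $a$ is absorbed by $\xi-q$, which decays exponentially because it vanishes on $\partial S$. Near $0$, $a$ is $h^2$ times a smooth function, and $(h_1,h_2)\mapsto h_1h_2/\zeta$ is bounded from $C^1$ functions vanishing at $0$ to Lipschitz functions. This proves the first two assertions.

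(a) Put
$$\hat q=\dot q-(\xi-q)a\,\dot\xi+A^{-1}B\,\dot{\bar\mu}.$$
On $\partial S$ we have $\hat q=\dot q$. So $\dot\xi=E\hat q$, and $(\dot h,\dot q)\mapsto(\dot h,\hat q)$ is an isomorphism. In these variables $D\mathcal F$ equals

$$(\dot h,\hat q)\mapsto\big(\bar\partial\dot h+k\,\bar\partial E\hat q,\ \bar\partial\hat q\big)$$

plus terms of order zero with smooth $O^*$ coefficients. (The poles are cancelled by (3.1).) These terms are compact.

The displayed operator is triangular. By Lemma 2.2(ii), its first diagonal entry is invertible on $\{\dot h(0)=0\}$. Its second diagonal entry is onto, with kernel spanned by $1$ and $\coth(\zeta/2)$. The index is therefore $2$, and in (b) and (c) it suffices to prove injectivity.

Consider any variation with $\dot t=\dot x=0$. By (3.6) and (3.7), the real vectors $(\dot\xi,\dot h)$ and $(\xi_s,h_s)$ are parallel on $\partial S$. Hence

$$\dot\mu/\mu_\zeta\ \text{ is real on }\partial S\text{ wherever }\mu_\zeta\ne0.\tag{3.10}$$

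Suppose also that $\dot\mu=0$ and that the variation respects (3.9). Then (3.7) gives $\dot\beta=0$, so $\dot\xi=0$ on $\partial S$. It follows in turn that $\dot\xi$, $\dot h$ and $\dot q$ vanish on $S$. So it remains to prove $\dot\mu=0$ in case (b), and $\dot x=\dot\mu=0$ in case (c).

(b) By (3.10) and Lemma 2.2(i), $\dot\mu/\mu_\zeta$ is constant. It vanishes at $0$.

(c) Let $\dot t=\dot p=0$. By (3.6), the left side of (3.7) vanishes at $\zeta_c$, so $\dot x=0$. The function $(V-c)\dot\mu/\mu_\zeta$ is bounded near $0$, $\zeta_c$ and $\bar\zeta_c$. By (3.10) and Lemma 2.2(i) it is a constant $C_0$. Varying (3.4) gives

$$\dot V-C_0\frac{(V-u_-)(V-u_+)}{2\ell\,(V-c)}=\dot V-V_\zeta\frac{\dot\mu}{\mu_\zeta}=-\frac{\dot p}{V}+O(V^{-2}).$$

Since $\dot V$ is affine in $V$, comparing coefficients of $1/V$ yields
$$2\ell\,\dot p=C_0(c-u_-)(c-u_+).$$
Thus $C_0=0$ and $\dot\mu=0$. ∎

## 4. Proof of Theorem 2

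Take the datum, lifted to $\mathbb R$, as the target. Its trivial discs are tame and regular, and (3.9) reads $\xi=Eq$. By Proposition 3.3(b) and the implicit function theorem, there is a locally unique disc of time $t$ and position $x$ for all $x$ and all $|t|\le\tau$. The time $\tau>0$ is uniform for nearby data.

These discs depend smoothly on $(t,x)$, and continuously on the datum together with all $(t,x)$-derivatives. The same is therefore true of $p$ and $u_\pm$, which are periodic in $x$ by local uniqueness.

Apply Lemma 3.2 with $X=y$. The density $f$ is constant along the smooth vector field $\partial_t+v\partial_x-p_x\partial_v$, which is tangent to $v=u_\pm$. So $f$ is the initial density composed with a smooth flow. It is therefore smooth up to $v=u_\pm$, and it depends continuously on the datum.

Lemma 2.1 now gives a solution, which is hyperbolic if $\tau$ is small. Any other smooth solution with the same datum has $u_z>0$, since $u_z$ is transported. Proposition 2.3 gives uniqueness. ∎

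The construction is local. A hyperbolic datum on an open interval yields a solution over any compact subinterval, for a time that is uniform under small perturbations of the datum.

## 5. A model shock

Derivatives of $\Gamma(t,y,v)$ are taken at fixed $v$. Its values at real $v$ are limits from above.

**Proposition 5.1.** *There is a generalized solution near $(t,y)=(0,0)$, with $p=p_*+y$ for a constant $p_*$, such that (3.8) holds with $\mu=M$. At the origin it has the following properties.*

*(i) The only zeros of $M_\zeta$ are simple zeros at $\zeta_c$ and $\bar\zeta_c$, where $\operatorname{Im}\zeta_c=\pi$.*

*(ii) At $v=c:=V(\zeta_c)$ we have $\Gamma_y\neq0$, and $\rho:=\Gamma_t/\Gamma_y$ satisfies $\operatorname{Im}\rho>0$.*

*(iii) $X_t=c$, $\;X_y=X_{yy}=0$, $\;X_{ty}<0$ and $X_{yyy}>0$.*

*Proof.* **Step 1: the singular profile.** Let $g(\nu)=3+2\nu^2+3\nu^4$. With $\nu=-\coth(\zeta/2)$, define

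$$G(\zeta)=\int_{-1}^1\frac{g(\nu')\,d\nu'}{\nu'-\nu}=g(\nu)\zeta+6\nu+6\nu^3.$$

On $\sigma=\pi$ we have $s=-2\operatorname{artanh}\nu$, so

$$\operatorname{Im}G=\pi g(\nu),\qquad \operatorname{Re}G=-2\sum_{n\ge2}\Big(\frac3{2n+1}+\frac2{2n-1}+\frac3{2n-3}\Big)\nu^{2n+1}.$$

Thus $\operatorname{Re}G'>0$ on $\partial S\setminus\{\pm i\pi\}$, and $G'$ has simple zeros at $\pm i\pi$. Since $G'$ is bounded, the maximum principle gives $\operatorname{Re}G'>0$ on $S\setminus\{\pm i\pi\}$. As $S$ is convex, $G$ is injective on $S$.

Put

$$\mu^*(\zeta)=G(\zeta+1)-G(1),\qquad \zeta_c=-1+i\pi,\qquad F^*=g\Big(\frac{\nu-\nu_0}{1-\nu_0\nu}\Big),\quad \nu_0=\tanh\tfrac12 .$$

Then $\operatorname{Im}\mu^*=\pi F^*$ on $\sigma=\pi$, and $\zeta_c$ corresponds to $\nu=\nu_0>0$. In the normalized variable $v=m+\ell\nu$, the density and the Cauchy integral of $\mu^*$ therefore satisfy

$$f'(c)=0,\quad f''(c)>0,\quad f'''(c)>0,\quad \operatorname{Re}\big(\Gamma(c+r)-\Gamma(c)\big)=-\kappa_0r^5+O(r^6),\tag{5.1}$$

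with $\kappa_0>0$.

**Step 2: a disc with $\mu=\mu^*$.** We use the linear profiles $u_0=(z-\frac12)/x$, $x>0$. For these,

$$M_0=xh,\qquad A=\mathcal A(x,M_0),\qquad \mathcal A(x,\mu)=\big(2x\sinh(\mu/2x)\big)^{-2}.$$

The function $\operatorname{Im}\mu^*/\sigma$ is smooth, positive, and equal to $8+O^*$ at the ends. Modify it by a cutoff in a small neighbourhood of $0$ so that it becomes constant near $0$, and call the result $\xi^*$. Put $h^*=\mu^*/\xi^*$. Outside that neighbourhood, $\operatorname{Im}h^*=\sigma$.

Let $S_\varepsilon=\{\zeta\in S:\operatorname{dist}(\nu,[-1,1])<\varepsilon\}$. This is a neighbourhood of $\partial S$ and of both ends. We use two elementary facts.

- A function that vanishes on $\partial S$, is continuous near $\partial S$, and decays exponentially is $o(1)/(1+|s|)$ on $S_\varepsilon$ as $\varepsilon\to0$.
- On $S_\varepsilon$, for complex $x$ with $(1+|s|)|x-\xi|$ small, the ratio $\mathcal A(x,\mu)/\mathcal A(\xi,\mu)$ is holomorphic in $x$ and close to $1$. This holds uniformly for $(\xi,h)$ near $(\xi^*,h^*)$.

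The first fact applies to $\xi^*-F^*$. Fix a small $\varepsilon$ and a symmetric real cutoff $\chi$ that is supported in $S_\varepsilon$ and equals $1$ on $S_{\varepsilon/2}$. Define

$$W^*=\chi\int_{F^*}^{\xi^*}\mathcal A(x,\mu^*)\,dx,\qquad q^*=\xi^*-W^*/A.$$

Then $W^*=0$ on $\partial S$. The function $\bar\partial W^*-A\bar\partial\xi^*$ vanishes near $0$. It also vanishes on $S_{\varepsilon/2}$, because $F^*$ and $\mu^*$ are holomorphic there. Since $\mu^*$ is injective, the formula

$$B(\mu^*)\,\overline{\mu^*_\zeta}=\bar\partial W^*-A\,\bar\partial\xi^*$$

defines a function $B\in C_c^\infty(\mathbb C\setminus\{0\})$ whose support avoids $\mu^*(\partial S)$.

For this target, $(\xi^*,h^*,q^*)$ is a tame disc of time $0$. It is cusped, because $\xi=\operatorname{Im}\mu/\pi$ and $h=\mu/\xi$ on $\sigma=\pi$. Let $p_*$ be its pressure. Proposition 3.3(c) gives a smooth family of discs with time $t$ and pressure $p_*+y$, and Lemma 3.2 applies to this family.

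**Step 3: smoothness of $f$.** Decrease $\varepsilon$ so that $B(\mu)=0$ on $S_\varepsilon$ for all nearby discs. Apply the first fact to $W/A=\xi-q$. By the second fact, the equation

$$\int_F^\xi\mathcal A(x,\mu)\,dx=W$$

has a unique solution $F$ on $S_\varepsilon$ with $(1+|s|)|F-\xi|$ small. It is bounded and symmetric, and it equals $\xi=f$ on $\partial S$. By (3.3), $\bar\partial F=0$.

As a function of $\nu$, $F$ therefore extends holomorphically across $(-1,1)$. Being bounded, it also extends across $\pm1$. Cauchy's formula on a contour around $[-1,1]$ shows that it is smooth in $(t,y,\nu)$. So the family is a generalized solution, and (i) holds.

**Step 4: the derivatives of $X$.** At the origin, evaluate (3.7) at $\zeta_c$ for the variations $\partial_t$ and $\partial_y$. This gives $X_t=c$ and $X_y=0$. At this point, (3.8) and (3.6) then give

$$-1=LV=-\gamma V_\zeta=\Theta(\partial_t,\partial_y)=\frac A\pi\operatorname{Im}\big(\Gamma_t\overline{\Gamma_y}\big).$$

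Since $A<0$ on $\partial S$, this proves (ii).

The equation $L\Gamma=0$ reads

$$\Gamma_v=X_y\Gamma_t+(v-X_t)\Gamma_y.\tag{5.2}$$

At the origin, with $r=v-c$, it says that $\Gamma_y=\Gamma_v/r$. By (5.1),

$$\operatorname{Re}\Gamma_y=-5\kappa_0r^3+O(r^4),\qquad \operatorname{Im}\Gamma_y=\pi f''(c)+\tfrac\pi2f'''(c)\,r+O(r^2).$$

In particular, (ii) means that $\operatorname{Re}\Gamma_t(c)<0$. One $y$-derivative of (5.2) gives

$$\Gamma_{vy}=X_{yy}\Gamma_t-X_{ty}\Gamma_y+r\,\Gamma_{yy}.$$

At $r=0$, the real part yields $X_{yy}=0$. The imaginary part then yields $X_{ty}=-f'''(c)/(2f''(c))<0$. The same identity now gives $\operatorname{Re}\Gamma_{yy}=-15\kappa_0r+O(r^2)$.

Two $y$-derivatives of (5.2) give, at $r=0$,

$$\Gamma_{vyy}=X_{yyy}\Gamma_t-X_{tyy}\Gamma_y-2X_{ty}\Gamma_{yy}.$$

The real part is $-15\kappa_0=X_{yyy}\operatorname{Re}\Gamma_t(c)$. Hence $X_{yyy}>0$. ∎

## 6. Discs for the model's own Cauchy data

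The target in §5 was auxiliary. To perturb the initial data, we need discs whose target is the model itself at an earlier time, with $B=0$.

Translate $x$ so that $X(0,0)=0$, and write $b=X_y$. Choose small concentric half-discs $\Delta'\Subset\Delta$ in $S$ around $\zeta_c$. Then choose a square $Q=[-r_0,r_0]^2$ so small that, for $(t,y)\in Q$:

- $X_{ty}<0$ and $X_{yyy}>0$;
- $\Gamma_y\neq0$ and $\operatorname{Im}\rho>0$ on $\Delta$;
- $|M_\zeta|$ is bounded below outside $\Delta'$ and its conjugate.

By Proposition 5.1(iii), $b>0$ on $Q\cap\{t\le0\}$ except at the origin. On $\Delta$ we have $\operatorname{Im}v\geq0$, and (5.2) reads

$$\Gamma_v=\Gamma_y\,(b\rho+v-X_t).\tag{6.1}$$

Hence **the profile is hyperbolic wherever $b>0$.** The same argument applies to every nearby generalized solution with $p_y=1$.

### 6.1 Extending the flow into the strip

We construct a smooth real vector field $Y$ on $Q\times S$, invariant under $\zeta\mapsto\bar\zeta$, such that

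$$YM=0,\qquad Y=L\ \text{ on }\partial S,\qquad Yt>b\ \text{ off }\partial S.\tag{6.2}$$

On $\Delta$, use the coordinates $(t,y,v)$ and set $Yv=-1$. Define the real numbers $Yt$ and $Yy$ by

$$\rho\,Yt+Yy=b\rho+v-X_t.$$

Then $Yt=b+\operatorname{Im}v/\operatorname{Im}\rho$, and (6.2) follows from (6.1). On the conjugate half-disc use the reflected field.

Outside $\Delta'$ and its conjugate, let $\theta=\cos(\sigma/2)/\cosh s$ and $V^\flat=m-\ell\tanh(s/2)$. Set

$$Yt=b+\theta,\qquad Yy=V^\flat-X_t,\qquad Y\zeta=-\gamma-\frac{\theta M_t+(V^\flat-V)M_y}{M_\zeta}.$$

This is smooth at $\zeta=0$, where $M_y=0$. It satisfies (6.2) by (3.8).

Join these fields by a partition of unity, which preserves (6.2). At the ends,

$$Y=b\,\partial_t+(u_\mp-X_t)\partial_y-\gamma\,\partial_s+O^*.\tag{6.3}$$

In particular, $Y$ and its derivatives are bounded.

**Lemma 6.1.** *For every square $Q'\subset Q$ centred at the origin, there are a smaller centred square $Q''$ and $\varepsilon>0$ with the following property. Every backward orbit of $Y$ starting in $Q''\times S$ reaches $\{t\le-\varepsilon\}$ in uniformly bounded time, without leaving $\frac34Q'\times S$.*

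*Proof.* Fix a flow time so short that orbits from $\frac12Q'\times S$ stay in $\frac34Q'\times S$. Consider a backward orbit from $(0,0,\zeta)$. Since $Yt\ge b\ge0$ for $t\le0$, the coordinate $t$ is nonincreasing along it.

Suppose $t$ stayed zero. Then (6.2) would force $\zeta\in\partial S$ and $b=0$ along the orbit. This gives $y\equiv0$ and then $V\equiv c$, contradicting $LV=-1$. The limiting flows in (6.3) also leave $\{t=0\}$, because $u_\pm\ne c$.

The final value of $t$ is thus a negative continuous function on the compactification of $S$ by its two ends. So it is at most $-2\varepsilon$ for some $\varepsilon>0$. The flow is uniformly Lipschitz in the starting point, and the lemma follows. ∎

Apply the lemma to $Q$ to obtain $Q_1=[-r_1,r_1]^2$. Apply it to $Q_1$ to obtain $Q_2=[-r_2,r_2]^2$. Use a common $\varepsilon<r_2$.

### 6.2 The discs

**Proposition 6.2.** *Let $-\varepsilon<t_0<0$. Take as target the model at time $t_0$, as a function of $x=X(t_0,y)$, with $B=0$. For $(t,y)\in Q_1$ with $t\ge t_0$, there is a smooth family of tame discs with time $t-t_0$, position $X(t,y)$ and $\mu=M(t,y,\cdot)$. These discs are trivial at $t=t_0$, regular where $b>0$, and cusped at the origin.*

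*Proof.* Follow $Y$ backward from $(t,y,\zeta)$ until it meets $\{t=t_0\}$, at a point $(t_0,y',\zeta')$. The intersection is unique and uniformly transversal. Put

$$\xi=X(t_0,y'),\qquad h=\zeta'.$$

Then $M_0(\xi,h)=M$, because $YM=0$. In particular $h(0)=0$. Since $Y$ is Lipschitz and tangent to $\partial S$, the distance to $\partial S$ changes by a bounded factor along orbits. By (6.3), at each end $\xi$ and $h-\zeta$ are real functions of $(t,y)$ plus $O^*$.

For $\zeta\neq0$ consider the closed complex two-form

$$\Omega=(dX-V\,dt)\wedge dV-dt\wedge dp=\iota_L(dt\wedge dy\wedge dV).$$

From $LM=0$ we get $\Omega\wedge dM=0$. Also $YM=0$, and $dM$ never vanishes, since $\Gamma_y\ne0$ on $\Delta$. Hence $\iota_Y\Omega=\psi\,dM$ for a smooth function $\psi$. Where $M_\zeta\ne0$, evaluating on $\partial_\zeta$ gives

$$\psi=(YX-V\,Yt)\,V_\zeta/M_\zeta.\tag{6.4}$$

So $\psi=0$ on $\partial S$, and $\psi/V_\zeta=O^*$ at the ends.

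Solve $YW=-\psi$ with $W=0$ at $t=t_0$. The closed form $\Omega+dW\wedge dM$ is annihilated by $\iota_Y$. It is therefore the pull-back, along the orbits, of its restriction $dx\wedge dV_0=A\,dx\wedge dM_0$ to $\{t=t_0\}$:

$$\Omega+dW\wedge dM=A\,d\xi\wedge dM.$$

Contracting with $\partial_{\bar\zeta}$ gives $\bar\partial W=A\bar\partial\xi$, so (3.3) holds.

Put $q=\xi-W/A$. Then $q=\xi$ on $\partial S$, and $q-\xi=O^*$ at the ends. Near $\zeta=0$, (2.1) and (6.4) give
$$\psi=M^{-2}YX+M^{-3}Yt+\text{smooth}.$$
Since $M$ is constant along orbits, integration and (3.1) yield

$$W=-\frac{X-\xi}{M^2}-\frac{t-t_0}{M^3}+\text{smooth},\qquad q=X+\frac{t-t_0}{M}+M\cdot\text{smooth}.$$

We thus have tame discs with the stated time and position. They are trivial at $t=t_0$ by construction, and regular where $b>0$ by (6.1).

At $(0,0,\zeta_c)$ the field $Y$ is a nonzero multiple of $\partial_s$, and it annihilates $\xi$ and $h$. Together with Proposition 5.1(i), this shows that the disc at the origin is cusped. ∎

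## 7. Proof of Theorem 1

We now mark the model by a superscript $\circ$. Let $u^\circ(t,x,z)$ be the model in physical variables. For $t\le0$ it is smooth and hyperbolic, except at $(t,x)=(0,0)$. We prescribe data at a time $t_0<0$; a time translation then gives the theorem.

**Step 1: periodic data.** We may assume that $J=X^\circ(0,(-r_0,r_0))$ has length less than $1$. Choose a compact interval $I\subset J$ whose interior contains $X^\circ(0,[-\frac34r_0,\frac34r_0])$. Choose smooth functions $\omega:\mathbb T\to J$ and $\vartheta:\mathbb T\to[0,\infty)$ such that $\omega(x)=x$ and $\vartheta=0$ on $I$, while $\vartheta$ is small and positive off $I$. For small $|t_0|$ set

$$u_0^\circ(x,z)=u^\circ\big(t_0-\vartheta(x),\omega(x),z\big).$$

This datum is smooth, periodic and hyperbolic. It agrees with the target of Proposition 6.2 on a neighbourhood of the range of $\xi$. As $t_0\to0$, it converges smoothly away from $x=0$ to a hyperbolic family.

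**Step 2: the outer solution.** Fix $\eta>0$ with $[-5\eta,5\eta]\subset X^\circ(0,(-r_2,r_2))$. Apply the local form of Theorem 2 to the limiting family. For small $|t_0|$, every $u_0$ near $u_0^\circ$ then has a smooth hyperbolic solution on

$$\{|x|\ge\eta,\ t_0\le t\le|t_0|\}.$$

These solutions and the model are bounded by $\Lambda/2$, for some $\Lambda$ independent of $t_0$. We now fix $t_0$, so small that also $2\Lambda|t_0|<\eta$.

**Step 3: the inner discs.** We claim that $D(\mathcal F,t,p)$ is invertible at each disc of Proposition 6.2 with $t\le0$. At the origin this is Proposition 3.3(c).

At any other such point, $b>0$. Take a kernel element, so that $\dot t=\dot p=0$, and subtract $\dot x/b$ times the variation $\partial_y$ of the family. The result has zero variation of time and of position. By Proposition 3.3(b), its variation of $\mu$ vanishes, and hence so does its variation of pressure, which is $-\dot x/b$. Thus $\dot x=0$, and the kernel element is zero by Proposition 3.3(b). The index is zero, so the claim follows.

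By compactness, invertibility persists on $K=[t_0,t_1]\times[-r_1,r_1]$ for some $t_1\in(0,|t_0|)$. Apply the implicit function theorem uniformly over $K$, with the gauge (3.9) centred at the model disc of parameter $(t,y)$.

For every $u_0$ in a $C^\infty$ neighbourhood of $u_0^\circ$, we obtain a smooth family of discs over $K$ with target $u_0$, time $t-t_0$ and pressure $p_*+y$. The functions $X$ and $u_\pm$ depend continuously on $u_0$ in $C^\infty(K)$.

These discs are trivial at $t=t_0$. Indeed, the pressure of $u_0^\circ$ has positive $x$-derivative on $I$. So $u_0$ has a trivial disc of pressure $p_*+y$ close to the model disc. This trivial disc satisfies (3.9), and local uniqueness applies.

**Step 4: the inner solution.** We have $X^\circ_y>0$ on $K\cap\{t\le0\}$ except at the origin, and $X_y^\circ(t,0)<0$ for $t>0$. So for $u_0$ near $u_0^\circ$ there is a first time $T$ at which $X_y$ vanishes, at a point $(T,y_*)$ near the origin. The inequalities $X_{yyy}>0$ and $X_{ty}<0$ persist on $K$. Hence $y_*$ is unique, and at $(T,y_*)$

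$$X_y=X_{yy}=0,\qquad \alpha_1:=-X_{ty}>0,\qquad \alpha_3:=X_{yyy}/6>0.\tag{7.1}$$

The point $(T,y_*)$ is a nondegenerate zero of $(X_y,X_{yy})$, so it depends continuously on $u_0$.

Let $K'=[t_0,T]\times[-r_2,r_2]$. By Lemma 6.1 and continuity, the backward orbits of the smooth field (2.2) that start over $K'$, with $u_-\le v\le u_+$, reach $t=t_0$ transversally without leaving $K$. By Lemma 3.2, $f$ is the initial density composed with this flow. It is therefore smooth up to $v=u_\pm$.

We obtain a generalized solution $(X,U)$ on $K'$ that depends continuously on $u_0$. For $t<T$ it defines a smooth solution of (1.1) with datum $u_0$, on a region containing $|x|\le4\eta$. This solution is hyperbolic by (6.1).

By Proposition 2.3, the inner and outer solutions agree for $2\eta\le|x|\le3\eta$. They join to a smooth periodic solution on $[t_0,T)$, which is unique by the same proposition. At $t=T$ it is smooth away from $x_*=X(T,y_*)$.

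Since $X_y\ge0$ and $X_{yyy}\ge c_0>0$ on $K'$,

$$|X(t,y_1)-X(t,y_2)|\ge \frac{c_0}{24}|y_1-y_2|^3.$$

As $U$ is smooth, this gives the $C^{1/3}$ bounds. Part (a) is proved.

**Step 5: asymptotics.** Put $\varphi=\int_0^zU_y\,dz'$. Then

$$u_x=U_y/X_y,\qquad w=-\varphi/X_y,\qquad X_yU_t+(U-X_t)U_y-\varphi U_z+1=0.\tag{7.2}$$

Evaluating at $(T,y_*)$, define

$$U_*=U,\qquad c=X_t,\qquad \phi=\varphi/\alpha_1,\qquad \kappa=\alpha_3^{1/2}\alpha_1^{-3/2}.$$

These depend continuously on $u_0$, which proves (c). By closeness to the model, $c=U_*(z_c)$ for some $z_c\in(0,1)$.

The zero-mean condition gives $\phi(0)=\phi(1)=0$, and (7.2) gives

$$(U_*-c)\phi'-U_*'\phi=-1/\alpha_1.$$

Differentiating yields the Rayleigh equation in (b). The identity also shows that $\phi(z_c)>0$, and that $\phi/(U_*-c)$ is strictly decreasing on each side of $z_c$. Hence $\phi>0$ on $(0,1)$.

Write $\hat y=y-y_*$. By (7.1) and Taylor's formula,

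$$\hat x=\alpha_1\tau\hat y+\alpha_3\hat y^3+O\big((\tau+\hat y^2)^2\big).$$

The real solution of $\hat x=\alpha_1\tau y_0+\alpha_3y_0^3$ is

$$y_0=\frac{\tau^{1/2}}{\alpha_1\kappa}\,\Psi\big(\kappa\hat x\tau^{-3/2}\big),$$

and $\tau+y_0^2$ is comparable to $\lambda^2$. Subtracting the two equations gives

$$(\hat y-y_0)\big[\alpha_1\tau+\alpha_3(\hat y^2+\hat yy_0+y_0^2)\big]=O\big((\tau+\hat y^2)^2\big).$$

The bracket is at least a constant times $\tau+\hat y^2$. So $\hat y-y_0=O(\tau+\hat y^2)$, and therefore $\hat y=y_0+O(\lambda^2)$.

The expansion $U=U_*+\alpha_1\hat y\,\phi'+O(\lambda^2)$ now gives (1.2). Likewise,

$$X_y=\alpha_1\tau+3\alpha_3y_0^2+O(\lambda^3)=\frac{\alpha_1\tau}{\Psi'(\kappa\hat x\tau^{-3/2})}\,\big(1+O(\lambda)\big).$$

Inserting this in (7.2) gives (1.3). ∎
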